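\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\e}{\mathsf e}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\DeclareMathOperator{\rank}{rank}

\begin{document}
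\title{The Gevrey threshold for Landau damping:\\ regularity in velocity and generic failure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Vlasov equations on $\T^d\times\R^d$ whose interaction potential has order $-1-\gamma$, with $\gamma\ge1$. We prove nonlinear Landau damping for all Gevrey indices $s\ge 1/(2+\gamma)$, endpoint included, assuming Gevrey regularity in the velocity variable only. In space, $H^\sigma$ with $\sigma>d/2$ suffices. For $s<1/(2+\gamma)$ and power-law potentials of either sign, we prove that rapid damping fails for Baire-generic nonnegative data, small or large: the gradient of the force does not even decay like a certain fixed power of $t$. The first result uses a weight that is bounded on a cone of frequencies which opens with the flow. The second uses a volume argument for a Volterra equation.
\end{abstract}

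\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

Collisionless plasmas and stellar systems are described by the Vlasov equation. On $\T^d=(\R/2\pi\Z)^d$, $d\ge1$, it reads
\begin{equation}\label{eq:V}
\left\{\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+F\cdot\nabla_vf=0,\qquad f(0)=f_{in},\\
&F(t,x)=-\sum_{k\ne0}ik\widehat W(k)\rho_k(t)e^{ik\cdot x},\qquad
\rho_k(t)=(2\pi)^{-d}\iint fe^{-ik\cdot x}\,dx\,dv.
\end{aligned}\right.
\end{equation}
The potential $W$ is real, and we assume throughout that
\[
|\widehat W(k)|\le C_W|k|^{-1-\gamma},\qquad\gamma\ge1.\qquad\text{We write }s_c=\frac1{2+\gamma}.
\]
Coulomb and Newton interactions have $\gamma=1$ and $s_c=1/3$.

Landau \cite{Landau} found that the force decays for the linearization of \eqref{eq:V} at a stable homogeneous state $f^0(v)$. Mouhot and Villani \cite{MV} proved the nonlinear statement for analytic and nearly analytic data, and their formal study of plasma echoes singled out the index $s_c$. Bedrossian, Masmoudi and Mouhot \cite{BMM} covered all $s>s_c$, for perturbations whose Fourier transform decays like $e^{-\lambda|k,\eta|^s}$ in both variables. They asked whether their theorem is false for every $s<s_c$, or whether cancellations might save it. For the Coulomb interaction, Grenier, Nguyen and Rodnianski \cite{GNR} gave a shorter proof, and Ionescu, Pausader, Wang and Widmayer \cite{IPWW} reached $s=1/3$, again with Gevrey regularity in both variables. Anisotropic Gevrey norms were used by Zillinger \cite{Z2} on time intervals polynomially long in the inverse size of the data. Potentials with $\gamma<1$, which we do not consider, are treated by Nguyen \cite{Nguyen}.

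The known obstructions come from particular solutions. Lin and Zeng \cite{LZ} found traveling waves close to $f^0$ in Sobolev spaces below $H^{3/2}$. Bedrossian \cite{Bed} built arbitrarily long nonlinear echo chains from small Sobolev data, near suitable small backgrounds. Zillinger \cite{Z1} identified $1/3$ as the threshold for a linearization at certain traveling wave-like solutions. Zhao and Zi \cite{ZZ} proved norm inflation near a Maxwellian in the presence of weak collisions. The closest result to ours is due to Luo \cite{Luo}. For the repulsive Coulomb interaction on $\T^3$, Luo constructs a small solution, depending on one space variable and with data just below the index $1/3$, whose profile converges in $H^{18}$ and diverges in $H^{1000}$.

This paper improves the picture on both sides of $s_c$. At and above $s_c$, Gevrey regularity in $x$ is not needed. Below $s_c$, it is the rapidly damped solutions that are exceptional.

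\subsection{The main results}

Fix an integer $M>d/2$ and a real number $\sigma>d/2$. For $\iota\in\{0,1\}$ put
\[
\norm h_{\lambda,s;\iota}^2=\sum_{|\alpha|\le M}\sum_{k\in\Z^d}\int\jap{k,\eta}^{2\sigma}e^{2\lambda(\iota|k|+|\eta|)^s}|\partial^\alpha_\eta\hat h(k,\eta)|^2\,d\eta.
\]
For $\iota=1$ this is the usual Gevrey norm with velocity weights. For $\iota=0$ it controls only $\sigma$ derivatives in $x$.

\begin{definition}
Let $\norm{f^0}_{\lambda_0,s;0}<\infty$ and $K^0_k(t)=\widehat W(k)|k|^2t\,\widehat{f^0}(kt)$. We say that $f^0$ satisfies \textup{\textbf{(P)}} if, for every $k\neq0$,
\[
1+\int_0^\infty e^{-zt}K_k^0(t)\,dt\ne0\qquad\text{for }\operatorname{Re}z\ge0.
\]
When $s=1$ we require this for $\operatorname{Re}z>-\lambda_0|k|$.
\end{definition}

This is the Penrose condition. It follows from the hypotheses of \cite[Theorem 1]{BMM}.

\begin{theorem}\label{thm:1}
Let $s_c\le s\le1$, $0<\lambda'<\lambda_0$ and $\iota\in\{0,1\}$, and let $f^0$ satisfy \textup{\textbf{(P)}}. There is $\epsilon_0>0$ such that, if $f_{in}=f^0+h_{in}$ and $\epsilon:=\norm{h_{in}}_{\lambda_0,s;\iota}\le\epsilon_0$, then \eqref{eq:V} has a unique global solution with $\jap v^Mf\in L^\infty_{loc}(H^\sigma_xL^2_v)$. For all $t\geq0$,
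\begin{equation}\label{eq:decay}
\sum_{k\ne0}\jap{k,kt}^{2\sigma}e^{2\lambda'((\iota+t)|k|)^s}|\rho_k(t)|^2\lesssim\epsilon^2.
\end{equation}
The profile $g(t,z,v)=f(t,z+tv,v)-f^0(v)$ is $O(\epsilon)$ in $H^\sigma$, and there is $g_\infty$ such that
\begin{equation}\label{eq:scatter}
\norm{g(t)-g_\infty}_{H^{\sigma-1}}\lesssim\epsilon e^{-\lambda't^s}.
\end{equation}
If $\iota=1$, then also $\norm{g(t)-g_\infty}_{\lambda'',s;1}\lesssim\epsilon e^{-(\lambda'-\lambda'')t^s}$ for every $0<\lambda''<\lambda'$.
\end{theorem}

For the converse, fix $\lambda,\mathfrak m>0$ and consider the complete metric space
\[
\cX=\Big\{f_{in}\ge0:\ \iint f_{in}=\mathfrak m,\quad\norm{f_{in}}_{\lambda,s;1}<\infty\Big\},
\]
with the distance given by the norm.

\begin{theorem}\label{thm:2}
Let $\widehat W(k)=w|k|^{-1-\gamma}$ with $w\in\R\setminus\{0\}$, and let $0<s<s_c$. There is $N=N(d,\gamma,s)$ such that the data $f_{in}\in\cX$ for which \eqref{eq:V} has a global solution with
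\begin{equation}\label{eq:poly}
\sup_{t\ge0}\ \jap t^N\norm{\nabla_xF(t)}_{L^\infty}<\infty
\end{equation}
form a meagre subset of $\cX$.
\end{theorem}

\begin{remark}
The case $\iota=1$ of Theorem \ref{thm:1} contains the damping statement of \cite{BMM} and adds the endpoint for every $\gamma$. The case $\iota=0$ removes the Gevrey regularity in $x$ from that statement and from the damping theorem of \cite{IPWW}.
\end{remark}

\begin{remark}
Every ball of $\cX$ around a homogeneous state contains data for which \eqref{eq:poly} fails. So for power-law potentials, and near any nonzero nonnegative stable state, Theorem \ref{thm:1} holds if and only if $s\ge s_c$. This answers the question in \cite{BMM} for all $d$, all $\gamma\ge1$ and both signs. Since $|\rho_k(t)|\lesssim\jap{k,kt}^{-j}\norm{\jap v^Mg(t)}_{H^j}$, the profile of a generic solution is also unbounded in weighted $H^{N+d+1}$.
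\end{remark}

\begin{remark}
Theorem \ref{thm:2} does not say that $F$ fails to tend to zero, and we have not tried to make $N$ small. It does not contain the theorem of \cite{Luo}, which describes one solution in more detail and on a finer scale of regularity.
\end{remark}

\subsubsection{Notation and conventions}
We write $\jap x=(1+|x|^2)^{1/2}$, $\Z^d_*=\Z^d\setminus\{0\}$ and
\[
\hat h(k,\eta)=(2\pi)^{-d}\iint he^{-ik\cdot x-i\eta\cdot v}\,dx\,dv.
\]
For a function of $v$ alone we drop the argument $k=0$. The letters $c,C$ denote positive constants that may change from line to line. A solution always has a force that is Lipschitz in $x$, locally uniformly in time, and it is constant along characteristics. The proofs of the two theorems are independent, and a few letters are reused between them.

\section{Outline of the proof}

\subsection{Summary and comparison with earlier proofs}

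With $\zeta=\eta-kt$, the profile solves
\begin{equation}\label{eq:g}
\partial_t\hat g(k,\eta)+\widehat W(k)\rho_k\,k\cdot\zeta\,\widehat{f^0}(\zeta)+\sum_{\ell\ne0}\widehat W(\ell)\rho_\ell\,\ell\cdot\zeta\,\hat g(k-\ell,\eta-\ell t)=0.
\end{equation}
Since $\rho_k(t)=\hat g(t,k,kt)$, integration in time gives
\begin{equation}\label{eq:rho}
\begin{gathered}
\rho_k+K^0_k*\rho_k=\hat h_{in}(k,kt)-\cN_k(t),\\
\cN_k(t)=\sum_{\ell\ne0}\int_0^t\widehat W(\ell)\,\ell\cdot k\,(t-\tau)\rho_\ell(\tau)\,\hat g(\tau,k-\ell,kt-\ell\tau)\,d\tau.
\end{gathered}
\end{equation}

For Theorem \ref{thm:1} we follow \cite{BMM} in coupling an $L^2_t$ estimate on $\rho$ to a commutator estimate on $g$ of the kind used in \cite{LO}. From \cite{IPWW} we take the idea that makes the endpoint accessible: the weight at frequency $r$ should decrease on the time scale $r^{1-s_c}$. The new difficulty is that regularity in $v$ alone is not propagated, because the flow turns roughness in $z$ into roughness in $v$. However, this roughness stays in a narrow cone around $\eta=0$, and the density is read on the planes $\eta=kt$, away from that cone. We use a weight that asks for no Gevrey regularity in the cone, and we let the cone open at a rate set by the force.

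For Theorem \ref{thm:2}, Baire's theorem reduces matters to showing that the solutions from an open set of data cannot all damp at a uniform rate. This use of category follows Hani \cite{Hani}; see \cite{AS} for the Euler equation. The constructions of \cite{Bed,Luo,ZZ} follow one wave packet over a background chosen for the purpose. Here the limiting profile is not ours to choose. It is only finitely smooth and need not be linearly stable, and we have no useful upper bound on the amplification of errors.

We therefore follow volumes rather than packets. Up to time $T$, echoes involve the modes $|k|\lesssim K=T^{1/(1+\gamma)}$. We find a space of perturbations of dimension about $KT$ on which the volume is multiplied by $e^{cK^2T}$. A ball of radius $e^{-K^\vartheta}$, $\vartheta<1$, then cannot have an image of polynomial size. The perturbations have frequency at most about $KT=K^{1/s_c}$, so for $s<s_c$ such a ball can be taken small in $\cX$. The computation is insensitive to errors of polynomial size because every Volterra operator, perturbed or not, has determinant one. Volume counts of a similar spirit give lower bounds for entropy in control theory \cite{CK}.

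\subsection{Anisotropic functional setting}

Choose $\lambda_1$ and $\nu\in(0,1/4)$ with $\lambda_1(1-2\nu)^s>\lambda'$ and $\lambda_2:=\lambda_1+2\nu/s_c<\lambda_0$. Fix $\lambda_3\in(\lambda_2,\lambda_0)$. Put
\[
\delta=\frac{s_c}2,\qquad\psi(x)=\frac1{1+x^\delta},\qquad\mu(x)=\min(x^\delta,x^{-\delta}),\qquad a(t)=1-\nu+\nu\psi(t).
\]
Then $-x\psi'(x)\approx\mu(x)$, and $x\psi(x)$ is increasing. Define $\omega(t,r)$ for $r\in\R$ by $\omega(t,0)=0$ and
\[
\omega':=\partial_r\omega=
\begin{cases}
\lambda_1s(1+r)^{s-1}+\nu(1+r)^{s_c-1}\big[1+\psi\big(t(1+r)^{s_c-1}\big)\big],&r\ge0,\\
(1+|r|)^{-1-\delta},&r<0.
\end{cases}
\]
The function $\omega$ is bounded below, increasing in $r$ and nonincreasing in $t$. For $r\ge0$ it satisfies $\lambda_1r^s-C\le\omega\le\lambda_2r^s$. Our multiplier is
\[
A(t,k,\eta)=\jap{k,\eta}^\sigma e^{\omega(t,r(t,k,\eta))},\qquad
r(t,k,\eta)=a(t)(\iota|k|+|\eta|)-\theta(t)\Big|k-\frac\eta t\Big|.
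\]
On the plane $\eta=kt$ we have
\[
r(t,k,kt)=y_k(t):=a(t)(\iota+t)|k|,
\]
whatever $\theta$ is. We may therefore define, without circularity,
\[
Z(t)^2=\sum_{k\ne0}|k|^{2-2\gamma}A(t,k,kt)^2|\rho_k(t)|^2,\qquad
\theta(t)=C_0\int_0^t\tau(\iota+\tau)Z(\tau)\,d\tau.
\]
The constant $C_0$ is fixed in \S\ref{sec:energy}. Finally, set
\[
\cE(t)^2=\sum_{|\alpha|\le M}\norm{A\,\partial_\eta^\alpha\hat g(t)}^2_{L^2_{k,\eta}},\qquad
\mathcal B(T)^2=\int_0^T\jap t^6Z(t)^2\,dt.
\]

\subsection{Uniform in time estimates}\label{sec:boot}

We work with the Galerkin system obtained by keeping the modes $|k|\le L$ in \eqref{eq:g}; no constant will depend on $L$ in the end. For given $\rho$, the sum in \eqref{eq:g} is a skew-adjoint operator that commutes with every function of $\zeta$, and $|\partial_t\zeta|\le L$. An energy estimate with the weight $e^{\lambda_3\jap\zeta^s}$, and a contraction for the finitely many $\rho_k$, give a local solution with $\norm g_{\lambda_3,s;\iota}<\infty$. It continues as long as $\sum_k\int|\rho_k|\,dt$ is finite. This justifies all computations below.

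\begin{proposition}[Bootstrap]\label{prop:boot}
There are $C_0,\epsilon_1>0$ such that $\mathcal B(T)\le\epsilon_1$ implies
\begin{align}
\sup_{[0,T]}\cE&\lesssim\epsilon+\mathcal B(T),\label{eq:bootE}\\
\mathcal B(T)&\lesssim\epsilon+\mathcal B(T)\sup_{[0,T]}\cE.\label{eq:bootB}
\end{align}
\end{proposition}

By Cauchy--Schwarz, the hypothesis gives $\theta(t)\lesssim C_0\epsilon_1\min(t^{3/2},1)$. Since $|a'(t)|\approx\mu(t)/t$, we may choose $\epsilon_1$, after $C_0$, so that
\begin{equation}\label{eq:theta}
\frac{\theta(t)}{t^2}\le\frac{|a'(t)|}2,\qquad\frac{\theta(t)}t\le\frac{\nu}{1+t}.
\end{equation}

\subsection{The category argument}

In the proof of Theorem \ref{thm:2} we take $f^0=0$, so that $g$ is the profile of the whole distribution. Given an integer $P\ge2d+10$, let $\cD_R\subset\cX$ be the set of data having a global solution with
\[
|\rho_k(t)|\le R\jap{k,kt}^{-2P-4}\qquad(k\ne0,\ t\ge0).
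\]
The profile is transported by the divergence-free field $\mathcal V=(-tF,F)(t,z+tv)$. For data in $\cD_R$ we have $\norm{\mathcal V(t)}_{C^P}\lesssim_R\jap t^{-P-3}$. Hence the flow $\Phi_{t,\tau}$ from time $\tau$ to time $t$ satisfies
\begin{equation}\label{eq:flow}
g(t)=g(\tau)\circ\Phi_{\tau,t},\qquad
\norm{\Phi_{t,\tau}-\mathrm{id}}_{C^P}\lesssim_R\jap{\min(t,\tau)}^{-P},\qquad t,\tau\in[0,\infty].
\end{equation}

\begin{proposition}\label{prop:interior}
Under the hypotheses of Theorem \ref{thm:2}, there is $P=P(d,\gamma,s)$ such that every $\cD_R$ has empty interior in $\cX$.
\end{proposition}

Proposition \ref{prop:boot} is proved in \S\S\ref{sec:est}--\ref{sec:upper}, and Proposition \ref{prop:interior} in \S\S\ref{sec:lower}--\ref{sec:volume}. The theorems follow in \S\ref{sec:final}.

\section{Toolbox}

\subsection{Inequalities for the weight}

\begin{lemma}\label{lem:weight}
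The following hold uniformly in $t$, which we omit.
\begin{itemize}
\item[(i)] For $y,y'\ge0$, $\ \omega(y+y')\le\omega(y)+\omega(y')-c\min(y,y')^{s_c}+C$. In particular $e^{\omega(r)}\lesssim e^{\omega(r')+\omega(y)}$ whenever $r\le r'+y$ and $y\ge0$.
\item[(ii)] If $|r-r'|\le y$, then $|e^{\omega(r)}-e^{\omega(r')}|\lesssim y\,e^{\omega(y)+\omega(r')}\big(\omega'(r)\omega'(r')\big)^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
On $[0,\infty)$, the function $\omega-\nu((1+r)^{s_c}-1)/s_c$ is concave and vanishes at $0$, so it is subadditive. Also $(y+y')^{s_c}\le y^{s_c}+s_cy'^{s_c}$ for $y'\le y$. This gives (i).

For (ii), suppose first that $y\le\max(1,|r'|/2)$. Then all values of $\omega'$ between $r$ and $r'$ are comparable, and we use the mean value theorem and (i). Otherwise $y\ge1$ and $|r|,|r'|\le3y$, so $\omega'(r')\gtrsim y^{-1-\delta}$. If $r\ge0$, then $\omega'(r)\gtrsim y^{s-1}$, hence $y(\omega'(r)\omega'(r'))^{1/2}\gtrsim1$ and (i) suffices. If $r<0$, the left side is $\lesssim e^{\omega(r')}$, and we use $y^{-\delta}e^{\omega(y)}\gtrsim1$.
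\end{proof}

Write $p_{k\ell}=\jap\ell^{-\sigma}+\jap{k-\ell}^{-\sigma}$. Since $\sigma>d/2$, Young's inequality gives
\begin{equation}\label{eq:young}
\sum_{k,\ell}\int p_{k\ell}\,|U(k,\eta)\,u_\ell\,V(k-\ell,\eta-\ell t)|\,d\eta\lesssim\norm U_{L^2}\norm u_{\ell^2}\norm V_{L^2}.
\end{equation}
Under \eqref{eq:theta} we have $|\nabla_\eta\log A|\lesssim1$. The Sobolev embedding on unit cubes then gives, for each $k$,
\begin{equation}\label{eq:trace}
\sup_\eta|A\hat g(k,\eta)|^2+\sup_{\text{lines }\mathcal L}\int_{\mathcal L}|A\hat g(k,\cdot)|^2\lesssim\sum_{|\alpha|\le M}\int|A\,\partial^\alpha_\eta\hat g(k,\eta)|^2\,d\eta.
\end{equation}

\subsection{Determinants and singular values}

We write $\varsigma_i$ for singular values and $\norm\cdot_1$ for the trace norm, and we use the standard properties of Fredholm determinants \cite{Simon}. In particular $\det(I+BC)=\det(I+CB)$, and
\begin{equation}\label{eq:detpert}
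|\det(I+B)|\ge e^{-2\norm B_1}\qquad\text{if }\norm B\le1/2.
\end{equation}
An operator on functions of $(k,t)$ is \emph{causal} if its output up to any time depends only on its input up to that time. We have
\begin{equation}\label{eq:causal}
\det(I+B)=1\qquad\text{for every causal trace class operator $B$ on }L^2.
\end{equation}
Indeed, suppose $Bu=zu$ with $u\ne0$, and let $\tau$ be the first time in the support of $u$. Then $z$ is an eigenvalue of the compression of $B$ to the times $[\tau,\tau+\varepsilon]$. By compactness, the norm of this compression tends to $0$ with $\varepsilon$. So $z=0$.

We also use a theorem of P\'olya \cite{Polya}: if $p$ is a monic complex polynomial of degree $q\ge1$, then
\begin{equation}\label{eq:polya}
\big|\{x\in\R:|p(x)|\le y^q\}\big|\le4y.
\end{equation}

The next lemma is proved by a positive commutator, in the manner of Mourre \cite{Mourre}. There is no restriction on the size of $G$.

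\begin{lemma}\label{lem:toeplitz}
Let $n,\kappa\geq1$, let $\cJ\subset[\kappa,2\kappa)$ be an interval of integers, and let $D=\operatorname{diag}((j/\kappa)^{2+\gamma})_{j\in\cJ}$. Let $G=(G_{j-j'})_{j,j'\in\cJ}$ be a complex Toeplitz matrix with $G_m=0$ for $|m|>n$. Then $I+GD^{-1}$ has at most $Cn\log(2n\kappa)$ singular values below $1/(2\pi\kappa)$, where $C=C(\gamma)$.
\end{lemma}

\begin{proof}
Identify $u$ with $\sum u_je^{ijz}$, and let $G(z)=\sum G_me^{imz}$. Assume that $u$ vanishes at the first $n$ and the last $n$ points of $\cJ$. Then $G$ acts on $u$ as multiplication by $G(z)$.

Cut the circle at points $z_l$, at most $2n+1$ in number, so that $\operatorname{Im}G$ has one sign on each arc. On each arc let $\Lambda(z)$ have slope $1$ and vanish at one endpoint, chosen so that $\Lambda\operatorname{Im}G\ge0$. By adding $O_\gamma(1)$ cuts we arrange that $|\Lambda|\le2^{-2-\gamma}$. As a distribution, $\Lambda'=1-\sum_lc_l\delta_{z_l}$ with $|c_l|\le1$. We have
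\[
\operatorname{Im}\jap{(D+G)u,\Lambda u}\ge\Big\langle\frac1{2i}[\Lambda,D]u,u\Big\rangle.
\]
Put $L(x,x')=(x^{2+\gamma}-x'^{2+\gamma})/(x-x')$. For $j,j'\in\cJ$, the entries of $\frac1{2i}[\Lambda,D]$ are
\[
\frac1{2\kappa}L\Big(\frac j\kappa,\frac{j'}\kappa\Big)\Big(\delta_{jj'}-\frac1{2\pi}\sum_lc_le^{-i(j-j')z_l}\Big).
\]
The term with $\delta_{jj'}$ is at least $3/(2\kappa)$. The function $L$ is holomorphic and bounded in $|x-3/2|\le1$, uniformly for $x'\in[1,2]$. By Taylor expansion, each of the other terms is within $C2^{-q}$ in norm of a matrix of rank $q$. Take $q\approx\log(2n\kappa)$ so that these errors add up to at most $1/(2\kappa)$.

On a subspace of codimension $O(n\log(2n\kappa))$ we obtain $2^{-2-\gamma}\norm{(D+G)u}\ge\norm u/\kappa$. Hence $\norm{(I+GD^{-1})Du}\ge\norm{Du}/\kappa$ there, and the min-max principle concludes.
\end{proof}

\section{Energy estimates on the $(\rho,g)$ system}\label{sec:est}

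\subsection{Estimate on the profile, \eqref{eq:bootE}}\label{sec:energy}

By \eqref{eq:theta},
\[
\partial_tr\le\Big(a'+\frac\theta{t^2}\Big)|\eta|-\frac{\theta'}t|\zeta|\le-C_0(\iota+t)Z|\zeta|.
\]
So the time derivative of $A$ contributes at most $-C_0(\iota+t)Z\,\mathcal C^2$ to $\frac12\frac d{dt}\cE^2$, where
\[
\mathcal C^2=\sum_{|\alpha|\le M}\big\|(|\zeta|\omega'(r))^{1/2}A\,\partial^\alpha_\eta\hat g\big\|_{L^2}^2.
\]
Write $X=(k,\eta)$, $Y=(\ell,\ell t)$ and $X'=X-Y$. The points $X$ and $X'$ have the same $\zeta$. Consequently $r=r(t,X)$ and $r'=r(t,X')$ satisfy $|r-r'|\le y_\ell(t)$, and Lemma \ref{lem:weight}(i) gives
\[
A(X)\lesssim p_{k\ell}A(X')A(Y),\qquad A(X)\lesssim A(k,kt)\jap\zeta^\sigma e^{\lambda_2|\zeta|^s}.
\]

Apply $\partial_\eta^\alpha$ to \eqref{eq:g} and pair with $A^2\partial^\alpha_\eta\hat g$. By the last two bounds and \eqref{eq:young}, the term with $f^0$ contributes $O(Z\cE)$, and the nonlinear terms in which a derivative falls on $\zeta$ contribute $O(Z\cE^2)$. In the remaining term, skew-adjointness allows us to replace one factor $A(X)$ by
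\[
A(X)-A(X')=\jap X^\sigma\big(e^{\omega(r)}-e^{\omega(r')}\big)+\big(\jap X^\sigma-\jap{X'}^\sigma\big)e^{\omega(r')}.
\]
For the first part we use Lemma \ref{lem:weight}(ii). For the second we use $|\zeta|\lesssim\jap t|X'|$. Considering separately $|Y|\le|X'|/2$ and its complement, we get
\[
|\zeta|\,\big|\jap X^\sigma-\jap{X'}^\sigma\big|\lesssim\jap t|Y|\max(\jap{X'},\jap Y)^\sigma.
\]
Altogether,
\[
|\zeta|\,|A(X)-A(X')|\lesssim p_{k\ell}|\ell|A(Y)A(X')\Big[(\iota+t)|\zeta|\big(\omega'(r)\omega'(r')\big)^{1/2}+\jap t^2\Big].
\]
Thus \eqref{eq:young} yields
\[
\frac12\frac d{dt}\cE^2\le(C-C_0)(\iota+t)Z\,\mathcal C^2+C\jap t^2Z(\cE^2+\cE),
\]
with $C$ independent of $C_0$. Take $C_0=C$. Since $\cE(0)\lesssim\epsilon$ and $\int_0^T\jap t^2Z\lesssim\mathcal B(T)$, Gr\"onwall's lemma gives \eqref{eq:bootE}.

\subsection{Linear damping}

Put $B(t,k)=\jap t^3|k|^{1-\gamma}A(t,k,kt)$, so that $\mathcal B(T)=\norm{B\rho}_{L^2([0,T];\ell^2)}$.

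We use Gelfand's theorem for Volterra equations \cite[Chapter 4]{GLS}. Let $\varpi\ge1$ be a continuous submultiplicative weight on $\R_+$ with $\varpi(0)=1$, and let $\varpi_\infty=\lim t^{-1}\log\varpi(t)$. If $K\in L^1(\varpi\,dt)$ and $1+\int_0^\infty e^{-zt}K\,dt$ has no zero in $\operatorname{Re}z\ge-\varpi_\infty$, then the resolvent kernel of $K$ belongs to $L^1(\varpi\,dt)$.

By \textbf{(P)}, this applies to $K_k^0$ with $\varpi_k(t)=e^{\lambda_3|kt|^s}$. The norm of $K_k^0$ in this space is $O(|k|^{-1-\gamma})$, so the Neumann series bounds the resolvents for all but finitely many $k$. Their norms are therefore bounded uniformly in $k$. By Lemma \ref{lem:weight}(i), $B(t,k)\lesssim B(\tau,k)\varpi_k(t-\tau)$ for $\tau\le t$. Young's inequality in \eqref{eq:rho} now gives
\begin{equation}\label{eq:lin}
\mathcal B(T)\lesssim\big\|B\,\hat h_{in}(k,kt)\big\|_{L^2_t\ell^2_k}+\norm{B\cN}_{L^2_t\ell_k^2}\lesssim\epsilon+\norm{B\cN}_{L^2_t\ell^2_k}.
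\end{equation}
In the last step we used $\lambda_2<\lambda_0$ and the Sobolev embedding in $\eta$.

\subsection{Estimate on the density, \eqref{eq:bootB}}

Define the time-response kernel
\[
Q_{k\ell}(t,\tau)=\frac{|k|^{1/2}|\ell|^{-\gamma}(t-\tau)B(t,k)}{B(\tau,\ell)\,A(\tau,k-\ell,kt-\ell\tau)}.
\]
In \S\ref{sec:upper} we prove that
\begin{equation}\label{eq:Q}
\sup_{k\neq0,\ t\le T}\ \sum_{\ell\ne0}\int_0^tQ_{k\ell}(t,\tau)^2\,d\tau\lesssim1.
\end{equation}
Given this, Cauchy--Schwarz implies
\[
|B\cN_k(t)|^2\lesssim\sum_{\ell\ne0}\int_0^t|B\rho_\ell(\tau)|^2\,|k|\,|A\hat g(\tau,k-\ell,kt-\ell\tau)|^2\,d\tau.
\]
Integrate in $t$. Since $|k|\,dt$ is arclength on the line $t\mapsto kt-\ell\tau$, we may apply \eqref{eq:trace} and then sum in $k$. We obtain $\norm{B\cN}_{L^2_t\ell^2_k}\lesssim\mathcal B(T)\sup\cE$. With \eqref{eq:lin}, this is \eqref{eq:bootB}.

\section{Plasma echoes: upper bound}\label{sec:upper}

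We prove \eqref{eq:Q}. Fix $k$ and $t$, and write
\[
u=t-\tau,\qquad y=y_\ell(\tau),\qquad r'=\max\big(r(\tau,k-\ell,kt-\ell\tau),0\big),
\]
\[
x=t|kt|^{s_c-1}=\Big(\frac t{|k|^{1+\gamma}}\Big)^{s_c},\qquad\Gamma=\frac{|kt|^{s_c}}t\big(\mu(t)+\mu(x)\big).
\]

\noindent\emph{Step 1. The gain from the weights.}
Since $\theta$ is nondecreasing, \eqref{eq:theta} gives $\theta(\tau)(\tau^{-1}-t^{-1})\le\frac12(a(\tau)-a(t))$. Hence
\[
y+r'\ge r(\tau,k,kt)\ge\tilde y:=y_k(t)+\tfrac12\big(a(\tau)-a(t)\big)(\iota+t)|k|.
\]
Suppose $|kt|\ge1$. We have $\psi(\tau b)-\psi(tb)\gtrsim\mu(tb)u/t$ for every $b>0$. Therefore
\begin{align*}
\omega(\tau,\tilde y)-\omega(\tau,y_k(t))&\gtrsim|kt|^{s_c}\mu(t)\,u/t,\\
\omega(\tau,y_k(t))-\omega(t,y_k(t))&\gtrsim|kt|^{s_c}\mu(x)\,u/t.
\end{align*}
For the second bound, integrate $\omega'(\tau,r)-\omega'(t,r)\geq0$ over $|kt|/4\le r\le|kt|/2$. Thus $\omega(\tau,\tilde y)-\omega(t,y_k(t))\ge c\Gamma u-C$. This also holds for $|kt|\le1$, since then $\Gamma u\le2$.

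Next, $\Gamma\ge|k|^{s_c}\jap t^{\delta-1}$. It follows that
\begin{equation}\label{eq:times}
\jap t/\jap\tau\lesssim(1+\Gamma u)^{1/\delta},\qquad 1+\Gamma u+\tau^{s_c}\gtrsim t^\delta.
\end{equation}
With Lemma \ref{lem:weight}(i) we arrive at
\[
Q_{k\ell}^2\lesssim p_{k\ell}^2\,q(\tau),\qquad
q(\tau)=\frac{|k|^{3-2\gamma}}{|\ell|^2}\,u^2\exp\big(-c\Gamma u-c\min(y,r')^{s_c}\big).
\]
As $\sum_\ell p_{k\ell}^2\lesssim1$, it suffices to bound $\int q\,d\tau$ uniformly in $k,\ell,t$.

\medskip\noindent\emph{Step 2. Transport: $y\le r'$.}
Since $y\ge\tau/2$, \eqref{eq:times} bounds this part of the integral by a multiple of
\[
|k|^{3-2\gamma}\Gamma^{-3}e^{-ct^\delta}\lesssim|k|^{3-2\gamma-3s_c}\le1.
\]
The last inequality holds because $\gamma\ge1$.

\medskip\noindent\emph{Step 3. Reaction: $r'<y$.}
Now $y_k(t)\le2y$, so $|\ell|\gtrsim|k|$. By \eqref{eq:theta},
\begin{equation}\label{eq:rprime}
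r'\ge\frac12|kt-\ell\tau|-\frac{|k|u}{4(1+\tau)}.
\end{equation}
If $\ell=k$, then $r'\ge|k|u/4$ and the integral is $O(|k|^{-2-2\gamma})$.

Let $\ell\ne k$, and put $m=|k|/(\Gamma t)$, so that $m\le1/(x\mu(x))$. From \eqref{eq:times} and \eqref{eq:rprime},
\[
|kt-\ell\tau|\lesssim(1+m)(1+r')(1+\Gamma u)^{1+1/\delta}.
\]
Since $kt-\ell\tau=(k-\ell)\tau+ku$, we also have $t\le|kt-\ell\tau|+2|k|u\lesssim r'+|k|u$. Hence
\[
r'^{s_c}+\Gamma u\gtrsim\min(t^{s_c},1/m)\ge x\mu(x).
\]
These two facts give
\[
q(\tau)\lesssim|k|^{1-2\gamma}\,\Gamma^{-2}\Big\langle\frac{kt-\ell\tau}{1+m}\Big\rangle^{-2}e^{-cx\mu(x)}.
\]
The integral in $\tau$ is at most a multiple of
\[
|k|^{-2\gamma}\Gamma^{-2}(1+m)e^{-cx\mu(x)}=x^{4+2\gamma}m^2(1+m)e^{-cx\mu(x)}.
\]
For $x\le1$ this is bounded because $m\le x^{-1-\delta}$. For $x\ge1$ it is bounded because $m\le1$ and $x\mu(x)=x^{1-\delta}$. This proves \eqref{eq:Q}, and with it Proposition \ref{prop:boot}. \qed

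\section{Plasma echoes: lower bound}\label{sec:lower}

We turn to Proposition \ref{prop:interior}. Suppose that $\cD_R$ contains a nonempty open subset $U$ of $\cX$. Fix $s_1$ and $\vartheta$ with
\[
s<s_1<s_c,\qquad s_1/s_c<\vartheta<1.
\]
Let $T$ be an even integer tending to infinity, and set
\[
K=T^{1/(1+\gamma)},\qquad n=\lceil T^\beta\rceil,\qquad t_0=n^3.
\]
We will choose $\beta>0$ small and then $P$ large, both in terms of $d,\gamma,s$. In \S\S\ref{sec:lower}--\ref{sec:volume}, the \emph{exponents} $C$ in $T^C$, $n^C$ and $h^{-C}$ depend only on $d$ and $\gamma$. Multiplicative constants may depend on anything that is fixed as $T\to\infty$.

\subsection{The reference solution}

\begin{lemma}\label{lem:base}
There is a solution $g^*$ whose datum lies in $U$, has compact support and has finite $\norm\cdot_{1,s_1;1}$ norm, with the following property. Its limit $\varphi=g^*(\infty)$ belongs to $C^P_c$, and $\zeta\mapsto\hat\varphi(-m\e_1,\zeta\e_1)$ is not identically zero for some integer $m\ge1$. Here $\e_1=(1,0,\dots,0)$.
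\end{lemma}

\begin{proof}
Cut off and mollify with nonnegative Gevrey functions of index in $(s_1,1)$, and normalize the mass. This shows that compactly supported data of the stated regularity are dense in $\cX$. Take one in $U$.

By \eqref{eq:flow}, the displacement and the Lipschitz constant of $\Phi_{\infty,0}$ are bounded uniformly over $U$. Add to the datum a nonnegative bump, supported in a very small ball at a very large value of $v_1$, and normalize again. If its amplitude is small enough, the new datum is still in $U$. The image of the bump under $\Phi_{\infty,0}$ has diameter less than $1$, and it is separated in $v_1$ from the rest of the support of $\varphi$. So the marginal of $\varphi$ in $(z_1,v_1)$ depends on $z_1$. Since $\varphi$ is real, this is the claim.
\end{proof}

Let $\varphi^n$ be a smooth, even truncation of $\varphi$ to the frequencies $|k,\eta|\le n$. For all $\alpha$, uniformly in $n$,
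\begin{equation}\label{eq:phin}
|\partial_\eta^\alpha\hat\varphi^n(k,\eta)|\lesssim_\alpha\jap{k,\eta}^{-P}.
\end{equation}
Let $H$ be the real Hilbert space of $u\in L^2([t_0,T];\ell^2(\Z^d_*))$ with $u_{-k}=\overline{u_k}$. The model for the linearized density equation is $I+\cK^0$, where
\[
(\cK^0u)_k(t)=\sum_{\ell\ne0}\int_{t_0}^t\widehat W(\ell)\,\ell\cdot k\,(t-\tau)\,\hat\varphi^n(k-\ell,kt-\ell\tau)\,u_\ell(\tau)\,d\tau.
\]

\subsection{The resonant zone}

For a large constant $C_1$, let
\[
\cZ=\big\{(k,t):\ t_0\le t\le T,\ \ |k|^{1+\gamma}\le C_1t,\ \ k=j\e\text{ with }j\ge1,\ \e\in\Z^d\text{ primitive},\ |\e|\le n\big\}.
\]
Let $\Pi_1$ be the restriction to $\cZ$, let $\Pi_2=I-\Pi_1$, and write $H_i=\Pi_iH$ and $\cK^0_{ij}=\Pi_i\cK^0\Pi_j$.

\begin{lemma}\label{lem:zone}
For $C_1$ and $T$ large, $\cK^0_{21}=0$ and $\norm{\cK^0\Pi_2}\le1/4$. Moreover, $\cK^0_{11}$ sends the mode $j'\e$ only to modes $j\e$ with $1\le j\le j'$.
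\end{lemma}

\begin{proof}
On the support of the kernel, $|k-\ell|\le n$ and $|kt-\ell\tau|\le n$. If $|\ell|^{1+\gamma}\le C_1\tau$, then
\[
|k\wedge\ell|=t^{-1}|(kt-\ell\tau)\wedge\ell|\le n(C_1/t_0)^{1/2}<1.
\]
So $k$ and $\ell$ are parallel, say $\ell=j'\e$ and $k=j\e$ with $\e$ primitive and $j'\ge1$. As $|jt-j'\tau|\le n<t_0\le\tau\le t$, we must have $1\le j\le j'$. This gives the first and the last assertion. It also gives $k=\ell$ when $|\e|>n$.

Since $k(t-\tau)=(kt-\ell\tau)-(k-\ell)\tau$, the kernel is bounded by a multiple of
\[
|\ell|^{-\gamma}(1+\tau\mathbf 1_{k\ne\ell})\jap{k-\ell,kt-\ell\tau}^{1-P}.
\]
Integration in $\tau$ gains $|\ell|^{-1}$, and integration in $t$ gains $|k|^{-1}\lesssim\jap{k-\ell}|\ell|^{-1}$. By Schur's test, the inputs with $|\ell|^{1+\gamma}>C_1\tau$ contribute $O(1/C_1)$ to the norm. The other inputs outside $\cZ$ have $k=\ell$ and $|\ell|>n$, and contribute $O(n^{-2})$.
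\end{proof}

\subsection{A correction of low rank with a large determinant}

\begin{proposition}\label{prop:det}
If $\beta$ is small and $T$ is large, there is an operator $\cR$ on $H_1$ such that
\[
\rank\cR\lesssim n^CKT,\qquad\norm{(I+\cK_{11}^0-\cR)^{-1}}\lesssim T^C,\qquad|\det(I+\cK^0_{11}-\cR)|\ge e^{cK^2T}.
\]
Moreover $\norm\cR\lesssim T^C$, and each $(\cR u)_k$, extended by zero to $\R$, has total variation $\lesssim T^C\norm u$.
\end{proposition}

\begin{proof}
\emph{Step 1. One direction at a time.}
Keep one vector from each pair $\pm\e$. By Lemma \ref{lem:zone}, $\cK^0_{11}$ is a direct sum of $O(n^d)$ complex linear operators, one for each $\e$. We argue over $\mathbb C$. Returning to $\R$ doubles ranks and squares the moduli of determinants.

On the mode $j\e$ use the variable $\xi=jt$. It ranges over
\[
J_j=\big[\,j\max(t_0,|j\e|^{1+\gamma}/C_1),\ jT\,\big],\qquad j\le C_1K.
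\]
We use the measure $d\xi$, which changes norms by at most $T^C$. Put $m=j'-j$, $w_\e=w|\e|^{1-\gamma}$ and $\varphi_m(\zeta)=\hat\varphi^n(-m\e,\zeta\e)$. The kernel from $(j',\xi')$ to $(j,\xi)$ becomes
\[
\frac{w_\e}{j'^{\,1+\gamma}}\Big(\xi-\xi'+\frac{m\xi'}{j'}\Big)_+\varphi_m(\xi-\xi'),\qquad0\le m\le n.
\]
Here $\varphi_m$ is supported in $[-n,n]$, and $\xi'/j'\ge t_0>n$. So the positive part is superfluous for $m\ge1$. Write $\cK^0_{11}=\cK^{\rm ec}+\cK^{\rm rem}$, where the echo operator $\cK^{\rm ec}$ has kernel
\[
w_\e\,m\,j'^{\,-2-\gamma}\,\xi'\varphi_m(\xi-\xi').
\]
Let $\tilde\varphi_m(v)=\int\varphi_m(\zeta)e^{-iv\zeta}d\zeta$. By \eqref{eq:phin}, for every $q$,
\begin{equation}\label{eq:phim}
|\partial_\zeta^q\varphi_m(\zeta)|\lesssim_qn^q\jap\zeta^{-P},\qquad|\tilde\varphi_m(v)|\lesssim_q\jap{v/n}^{-q}.
\end{equation}

\emph{Step 2. Freezing $\xi'$.}
For $\kappa=1,2,4,\dots$, cut $\R_+$ into \emph{windows} $\mathcal I=[l\kappa,(l+1)\kappa)$. The set $\cJ$ of $j\in[\kappa,2\kappa)$ with $\mathcal I\subset J_j$ is an interval, because both endpoints of $J_j$ increase with $j$. Call $\cJ\times\mathcal I$ a \emph{cell}. The cells are disjoint, and there are $O(T)$ of them for each $\e$ and $\kappa$.

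On a cell, expand in the basis $e^{iv\xi}$ with $v\in(2\pi/\kappa)\Z$. For $|v|\le n^2$, let $\cK^{\rm fr}$ act on the coefficients of $e^{iv\xi}$ by the strictly triangular matrix
\[
\eta\,\mathsf B,\qquad\mathsf B_{jj'}=w_\e\,m\,j'^{\,-2-\gamma}\tilde\varphi_m(v)\mathbf 1_{m\ge1},\qquad j,j'\in\cJ.
\]
Here $\eta\in\mathcal I$ is a point that may depend on the cell and on $v$; it is chosen in Step 4. For $|v|>n^2$, and outside the cells, let $\cK^{\rm fr}=0$. There are $O(n^CKT)$ such matrices in all.

\medskip\emph{Step 3. The error.}
Consider the subadditive quantity
\[
\mathfrak n(E)=\inf_{E_1}\big(\rank E_1+K\norm{E-E_1}_1\big)\ \ge\ \sum_i\min\big(1,K\varsigma_i(E)\big).
\]
We claim that, for any choice of the points $\eta$,
\begin{equation}\label{eq:nE}
E:=\cK^0_{11}-\cK^{\rm fr}\qquad\text{satisfies}\qquad\mathfrak n(E)\lesssim n^CKT.
\end{equation}

Each block of $\cK^{\rm rem}$ is $w_\e j'^{\,-1-\gamma}$ times convolution with $\zeta\varphi_m$ or $\zeta_+\varphi_0$. These functions are $O(n)$ in $H^1$, so their Fourier transforms are $O(n)$ in $L^1$. By Fourier inversion the convolution is an integral of rank one operators between intervals of length at most $j'T$. Thus
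\[
\norm{\cK^{\rm rem}}_1\lesssim n^CT\sum_{j'\le C_1K}j'^{\,-\gamma}\lesssim n^CT.
\]

For $\cK^{\rm ec}-\cK^{\rm fr}$, divide the output variable into \emph{rows} $\{j\}\times([l,l+1)\cap J_j)$, $l\in\Z$. Call a row \emph{good} if it lies in a cell $\cJ\times\mathcal I$, at distance at least $n$ from the ends of $\mathcal I$, and $j+n\in\cJ$. Fix $\e$ and $\kappa$. Each cell has $O(n\kappa)$ bad rows, and $O(\kappa^2)$ rows lie outside the cells. Summing over $\e$ and $\kappa$, there are $O(n^CKT)$ bad rows.

By \eqref{eq:phim} and the restriction $|v|\le n^2$, the output of either operator on a row extends to a function in $H^q([l,l+1])$ of norm $\lesssim_qT^Cn^{2q}\norm u$. So the singular values of this piece are $\lesssim_qT^Cn^{2q}i^{-q}$. For $q$ large in terms of $\beta$, those with $i\ge n^3$ have sum at most $1/K$. Each bad row therefore contributes $O(n^3)$ to $\mathfrak n$.

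On the good rows of a cell, all inputs come from the same cell. There, convolution with $\varphi_m$ agrees with periodic convolution on $\mathcal I$. The latter has eigenvalues $\tilde\varphi_m(v)$, and so has trace norm $O(n\kappa)$. The factor $\xi'$ and all the points $\eta$ are within $\kappa$ of the left end of $\mathcal I$. By \eqref{eq:phim}, the frequencies $|v|>n^2$ contribute less than any power of $T^{-1}$. Hence each pair $(j,j')$ contributes $O(n^2\kappa^{-\gamma})$ to the trace norm of the difference, and each cell contributes $O(n^3\kappa^{1-\gamma})=O(n^3)$. The total over all cells is $O(n^CT)$. This proves \eqref{eq:nE}.

\medskip\emph{Step 4. Many of the matrices have a large inverse.}
Take $\e=\e_1$, and let $m_0$ be the least $m$ allowed in Lemma \ref{lem:base}. Then $\varphi_m=0$ for $1\le m<m_0$. For $T$ large, $|\tilde\varphi_{m_0}|\ge c$ on some fixed interval.

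Choose a dyadic $\kappa\in[c_1K,2c_1K]$, with $c_1$ a small constant. Each of the $T/2$ windows in $[\kappa T/2,\kappa T)$ then has $\cJ=[\kappa,2\kappa)\cap\Z$. Fix one of the $\gtrsim\kappa$ frequencies $v$ in the interval just found, and put $q=\lfloor(\kappa-1)/m_0\rfloor$. The $(\kappa,\kappa+qm_0)$ entry of
\[
(I+\eta\mathsf B)^{-1}=\sum_{l\ge0}(-\eta\mathsf B)^l
\]
is a polynomial in $\eta$ of degree $q$, the same for all these windows. Its leading coefficient comes from the single chain with $q$ steps of length $m_0$. So it has modulus at least $(c_2\kappa^{-2-\gamma})^q$, with $c_2$ independent of $c_1$.

By \eqref{eq:polya}, this entry exceeds $e^q$ in modulus outside a set of $\eta$ of measure at most $4e\kappa^{2+\gamma}/c_2$. For $c_1$ small, this measure is at most $\kappa T/4$. In at least $T/4$ windows we can therefore choose $\eta$ outside that set. Choose all other points $\eta$ arbitrarily. We have shown that
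\begin{equation}\label{eq:many}
\norm{(I+\eta\mathsf B)^{-1}}\ge e^{cK}\qquad\text{for at least $cKT$ of the matrices.}
\end{equation}

\emph{Step 5. Definition of $\cR$.}
Let $\varrho=(2\pi C_1K)^{-1}$. In each matrix $I+\eta\mathsf B$, replace the singular values below $\varrho$ by $1$. This turns $I+\cK^{\rm fr}$ into an operator $\cM$ with $\norm{\cM^{-1}}\le1/\varrho$. By Lemma \ref{lem:toeplitz}, $\cM-I-\cK^{\rm fr}$ has rank $O(n^CKT)$.

Since $\det(I+\eta\mathsf B)=1$, the determinant of each modified matrix has modulus at least $\max(1,\varrho\norm{(I+\eta\mathsf B)^{-1}})$. By \eqref{eq:many}, $|\det\cM|\ge e^{cK^2T}$.

Let $\Pi$ be the spectral projection of $|E|$ onto $(\varrho/2,\infty)$, and let $E'=E(I-\Pi)$. Then $\norm{E'}\le\varrho/2$, and \eqref{eq:nE} gives $\rank\Pi+K\norm{E'}_1\lesssim n^CKT$. Define
\[
\cR=E\Pi-(\cM-I-\cK^{\rm fr}),\qquad\text{so that}\qquad I+\cK^0_{11}-\cR=\cM(I+\cM^{-1}E').
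\]
The bounds on the rank and on the inverse follow. By \eqref{eq:detpert}, the determinant has modulus at least $\exp(cK^2T-O(n^CKT))$, which suffices for $\beta$ small.

Finally, $\cR u$ is the sum of an output of $\cK^0_{11}$, which is $\lesssim T^C\norm u$ in each $H^1(J_j)$, and a function of norm $\lesssim T^C\norm u$ which on each window is a trigonometric polynomial with frequencies at most $n^2$. This gives the last assertion.
\end{proof}

\section{Expansion of volume}\label{sec:volume}

\subsection{A family of perturbations}

Let $V\subset H_1$ be the range of $\cR$, and let $\mathbb B$ be the open ball in $V$ with center $0$ and radius
\[
\epsilon_T=\exp(-K^\vartheta).
\]
Let $h=T^{-Q}$, with $Q=Q(d,\gamma)$ to be chosen. Fix a nonzero radial Schwartz function $\chi\ge0$ on $\R^d$ such that $\hat\chi$ is nonnegative and compactly supported. For $y\in V$, extended by zero in time, put
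\[
Ly=\chi(hv)\sum_kc_k\int y_k(\tau)e^{ik\cdot(z+\tau v)}\,d\tau,\qquad
c_k^{-1}=\int_\R h^{-d}\hat\chi(kt/h)\,dt.
\]
The function $Ly$ is real and has mass zero. Its free density $\widehat{Ly}(k,kt)$ is the convolution of $y_k$ with a probability density supported in $|t|\lesssim h$. The bound on the total variation in Proposition \ref{prop:det} therefore gives
\begin{equation}\label{eq:mollify}
\big\|\widehat{L\cR u}(k,kt)-\cR u\big\|_H\lesssim T^Ch^{1/2}\norm u.
\end{equation}

For $y\in\mathbb B$, prescribe at time $t_0$ the profile
\[
g^y(t_0)=(1-m_T)\,g^*(t_0)+\epsilon_T^{1/2}\chi(hv)+Ly.
\]
The number $m_T$, which does not depend on $y$, is chosen to make the mass equal to $\mathfrak m$. Since $|Ly|\lesssim T^C\epsilon_T\chi(hv)$, this profile is nonnegative. The last two terms have frequencies $\lesssim KT$, and $(KT)^{s_1}=K^{s_1/s_c}=o(K^\vartheta)$. So
\begin{equation}\label{eq:small}
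m_T+\big\|\epsilon_T^{1/2}\chi(hv)+Ly\big\|_{1,s_1;1}\lesssim\epsilon_T^{1/3},
\end{equation}
and the same holds with any fixed number of velocity weights. As in \cite{Bed,Luo}, we obtain initial data by solving backward.

\begin{lemma}\label{lem:back}
If $\beta$ is small and $T$ is large, then for all $y\in\mathbb B$ the solution $g^y$ exists on $[0,t_0]$, and $g^y(0)\in U$.
\end{lemma}

\begin{proof}
We give the a priori estimates. They yield existence through the usual local theory and approximation by analytic data, as in \cite[\S2.3]{BMM}. For $0<\lambda_*\le t_0^{-4}$ let
\[
A_*(X)=\jap X^{d+2}e^{\lambda_*\jap X^{s_1}},\qquad\mathcal Y^2=\sum_{|\alpha|\le M}\norm{A_*\partial_\eta^\alpha\hat g}_{L^2}^2.
\]
In the notation of \S\ref{sec:energy}, and uniformly in $\lambda_*$,
\[
\jap{X'}\,|A_*(X)-A_*(X')|\lesssim\big(1+\lambda_*\jap X^{\frac{s_1}2}\jap{X'}^{\frac{s_1}2}\big)A_*(X')A_*(Y)\big(\jap Y^{-d-1}+\jap{X'}^{-d-1}\big).
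\]
This follows from the mean value theorem if $|Y|\le\jap{X'}/2$, and from the subadditivity of $\jap\cdot^{s_1}$ otherwise. Suppose that
\[
b(t)\ge\jap t\,\big\||\ell|^{-\gamma}A_*(\ell,\ell t)\rho_\ell(t)\big\|_{\ell^2},
\]
and let $\lambda_*$ decrease at the rate $Cb\lambda_*$ in the direction of the evolution. The computation of \S\ref{sec:energy} then shows that $\mathcal Y$ grows at rate at most $Cb\mathcal Y$.

Assume for the moment that
\begin{equation}\label{eq:backboot}
\mathcal Y\le t_0,\qquad|\rho_\ell(t)|\le2R\jap{\ell,\ell t}^{-2P-4}\quad\text{for }0<|\ell|\le t_0^3.
\end{equation}
For these $\ell$ and for $t\le t_0$, the exponential in $A_*(\ell,\ell t)$ is bounded. The other $\ell$ contribute $O(t_0^{-2}\mathcal Y)$, by \eqref{eq:trace} for $A_*$. We may thus take $b=C(\jap t^{-2}+t_0^{-1})$, whose integral over $[0,t_0]$ is bounded. So under \eqref{eq:backboot}, $\mathcal Y$ and $1/\lambda_*$ grow by at most a constant factor.

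Apply this forward to $g^*$, starting from $\lambda_*=t_0^{-4}$. By continuity, $\mathcal Y\lesssim1$ on $[0,t_0]$ with $\lambda_*\approx t_0^{-4}$. By \eqref{eq:small}, the same is true of $g^y(t_0)$. Now apply it backward to $g^y$. As long as $\mathcal Y\le t_0$, the weighted $L^2$ estimate for the difference of two solutions gives
\[
\norm{\jap v^M(g^y-g^*)(t)}_{L^2}\lesssim e^{Ct_0^2}\epsilon_T^{1/3}\le\epsilon_T^{1/4},
\]
provided $\beta$ is small. This improves the second bound in \eqref{eq:backboot}. By continuity, \eqref{eq:backboot} and $\mathcal Y\lesssim1$ hold down to $t=0$.

Thus $g^y(0)-g^*(0)$ is $O(\epsilon_T^{1/4})$ in weighted $L^2$, and it is bounded for the multiplier $e^{ct_0^{-4}\jap X^{s_1}}$. Use the first fact for $|X|\le t_0^{5/(s_1-s)}$ and the second for larger $|X|$. For $\beta$ small we get $\norm{g^y(0)-g^*(0)}_{\lambda,s;1}\to0$, uniformly in $y$. The sign and the mass are conserved, so $g^y(0)\in U$.
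\end{proof}

Since $U\subset\cD_R$, every $g^y$ is global and obeys \eqref{eq:flow}. Write $\norm g_*=\norm{\jap v^{d+2}g}_{H^{d+3}}$. From \eqref{eq:flow}, \eqref{eq:small} and $\varphi\in C^P_c$ we obtain
\begin{equation}\label{eq:close}
\sup_{t\ge t_0}\norm{g^y(t)-\varphi^n}_*\lesssim T^Cn^{-P}.
\end{equation}

\subsection{The equation for differences}

Let $u(y)\in H$ be the density of $g^y$ on $[t_0,T]$; then $\norm{u(y)}\lesssim1$. Fix $y,y'\in\mathbb B$ and let $\Phi$ be the flow of $g^{y'}$. Duhamel's formula for $g^y-g^{y'}$ along $\Phi$ gives the exact identity
\begin{equation}\label{eq:diff}
(I+\cK)\big(u(y)-u(y')\big)=S(y-y').
\end{equation}
Here, with $F[u]$ the force generated by $u$,
\begin{gather*}
(Sy)_k(t)=\widehat{Ly\circ\Phi_{t_0,t}}(k,kt),\qquad
(\cK u)_k(t)=\int_{t_0}^t\widehat{G(\tau)\circ\Phi_{\tau,t}}(k,kt)\,d\tau,\\
G(\tau)=F[u](\tau,z+\tau v)\cdot(\nabla_v-\tau\nabla_z)g^y(\tau).
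\end{gather*}
Replacing $\Phi$ by the identity and $g^y$ by $\varphi^n$ turns $\cK$ into $\cK^0$.

\begin{lemma}\label{lem:compare}
Uniformly in $y,y'\in\mathbb B$,
\[
\norm{\cK-\cK^0}\lesssim T^Cn^{-P},\qquad\norm{\Pi_1\cK}_1\lesssim T^C,\qquad\norm{\Pi_1(\cK-\cK^0)}_1\lesssim T^Cn^{-P/2},
\]
\[
\norm{S\cR-\cR}_1\lesssim T^C\big(h^{1/2}+h^{-C}n^{-P}\big).
\]
\end{lemma}

\begin{proof}
For any function $G$, and for $t,\tau\ge t_0$, Cauchy--Schwarz in $v$ and \eqref{eq:flow} give
\[
\big\|\hat G(k,kt)\big\|_{\ell^2_k}\lesssim\norm{\jap v^dG}_{L^2},\qquad
\norm{\jap v^d(G\circ\Phi_{\tau,t}-G)}_{L^2}\lesssim t_0^{-P}\norm{\jap v^d\nabla G}_{L^2}.
\]
Because $\gamma\ge1$, we have $\norm{\jap v^{d+2}G(\tau)}_{H^1}\lesssim T^2\norm{u(\tau)}_{\ell^2}\norm{g^y(\tau)}_*$. With \eqref{eq:close}, this proves the first bound. The last bound follows in the same way from \eqref{eq:mollify}, from $\norm{\jap v^dLy}_{H^1}\lesssim T^Ch^{-C}\norm y$, and from $\rank\cR\lesssim T^C$.

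For the other two, write
\[
\widehat{G(\tau)\circ\Phi_{\tau,t}}(k,kt)=(2\pi)^{-d}\iint G(\tau,z,v)\,e^{-ik\cdot x(t)}\,dz\,dv.
\]
Here $x(t)$ is the trajectory with $x(\tau)=z+\tau v$ and $\dot x(\tau)=v$, so $|\dot x|\lesssim\jap v$ and $|\ddot x|\lesssim1$. The integral vanishes at $t=\tau$, by integration by parts. We may therefore differentiate $(\cK u)_k$ twice in $t$, and we find
\[
\norm{(\cK u)_k}_{H^2([t_0,T])}\lesssim T^C\norm u\qquad\text{for }|k|\le C_1K.
\]
Hence $\varsigma_i(\Pi_1\cK)\lesssim T^Ci^{-2}$, and the same holds for $\cK^0$. It follows that $\varsigma_i(\Pi_1(\cK-\cK^0))\lesssim T^C\min(n^{-P},i^{-2})$. Now sum in $i$.
\end{proof}

For $P$ large, Lemmas \ref{lem:zone} and \ref{lem:compare} give $\norm{\cK\Pi_2}\le1/2$. Eliminating the component in $H_2$ from \eqref{eq:diff}, we get
\begin{equation}\label{eq:eff}
(I+\widetilde\cK)\,\Pi_1\big(u(y)-u(y')\big)=\widetilde S(y-y'),
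\end{equation}
where
\[
\widetilde\cK=\cK_{11}-\cK_{12}(I+\cK_{22})^{-1}\cK_{21},\qquad
\widetilde S=\big(\Pi_1-\cK_{12}(I+\cK_{22})^{-1}\Pi_2\big)S.
\]
The inverse is a Neumann series, so $\widetilde\cK$ is causal. It is of trace class by Lemma \ref{lem:compare}. By \eqref{eq:causal},
\begin{equation}\label{eq:detone}
\det(I+\widetilde\cK)=1.
\end{equation}
Since $\cK^0_{21}=0$, Lemma \ref{lem:compare} also gives
\[
\big\|(\widetilde\cK-\widetilde S\cR)-(\cK^0_{11}-\cR)\big\|_1\lesssim T^C\big(h^{1/2}+h^{-C}n^{-P/2}\big).
\]
Choose $Q$, and then $P$ in terms of $Q$ and $\beta$, so that the right side times $\norm{(I+\cK_{11}^0-\cR)^{-1}}$ tends to zero. By Proposition \ref{prop:det} and \eqref{eq:detpert}, for all $y,y'\in\mathbb B$,
\begin{equation}\label{eq:detbig}
I+\widetilde\cK-\widetilde S\cR\ \text{ is invertible},\qquad|\det(I+\widetilde\cK-\widetilde S\cR)|\ge\tfrac12e^{cK^2T}.
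\end{equation}
Comparing with \eqref{eq:detone}, we see in particular that $V\ne\{0\}$.

\subsection{Proof of Proposition \ref{prop:interior}}

Define
\[
\Psi:\mathbb B\to V,\qquad\Psi(y)=y-\cR\,\Pi_1u(y).
\]

\emph{The map $\Psi$ is injective.} Suppose $\Psi(y)=\Psi(y')$, and put $u_1=\Pi_1(u(y)-u(y'))$. Then $y-y'=\cR u_1$, so \eqref{eq:eff} becomes $(I+\widetilde\cK-\widetilde S\cR)u_1=0$. By \eqref{eq:detbig}, $u_1=0$, and so $y=y'$.

\emph{Its Jacobian is large.} For fixed $T$, the operators $\cK$ are Volterra operators with uniformly bounded operator-valued kernels. So $(I+\cK)^{-1}$ is uniformly bounded, and $u$ is Lipschitz by \eqref{eq:diff}. As $y\to y'$, we have $g^y\to g^{y'}$ in $\norm\cdot_*$, uniformly on $[t_0,T]$; this follows from the weighted $L^2$ difference estimate and interpolation with the bounds given by \eqref{eq:flow}. Hence $\cK$ converges in norm, and $u$ is differentiable at $y'$. Taking the operators at $y=y'$, we obtain from \eqref{eq:eff}
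\[
D\Psi(y')=I-\cR(I+\widetilde\cK)^{-1}\widetilde S\qquad\text{on }V.
\]
By \eqref{eq:detone},
\[
{\det}_V\,D\Psi(y')={\det}_{H_1}\big(I-(I+\widetilde\cK)^{-1}\widetilde S\cR\big)={\det}_{H_1}\big(I+\widetilde\cK-\widetilde S\cR\big).
\]
By \eqref{eq:detbig}, this has modulus at least $\frac12e^{cK^2T}$.

\emph{Its image is small.} The set $\Psi(\mathbb B)$ lies in a ball of radius $T^C$, for $T$ large. The area formula now gives
\[
\tfrac12e^{cK^2T}\epsilon_T^{\dim V}\le T^{C\dim V}.
\]
Since $\dim V\lesssim n^CKT$, this means
\[
K^2T\lesssim n^CKT\,(K^\vartheta+\log T).
\]
As $\vartheta<1$, this is false for large $T$ once $\beta$ is small. All conditions on $\beta$, $Q$ and $P$ involved only $d$, $\gamma$ and $s$. \qed

\section{Final steps of the proofs}\label{sec:final}

\subsection{Proof of Theorem \ref{thm:1}}

Proposition \ref{prop:boot} and the continuity of $\mathcal B$ show that, for $\epsilon$ small, the Galerkin solutions are global and satisfy $\sup\cE+\mathcal B(\infty)\lesssim\epsilon$, uniformly in $L$. By \eqref{eq:trace}, the sums in \eqref{eq:g} converge uniformly in $L$, and the functions $\hat g(t,k,\eta)$ are locally equicontinuous in $(t,\eta)$. A subsequence therefore converges to a solution of \eqref{eq:g}.

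Put $\lambda_4=\lambda_1(1-2\nu)^s>\lambda'$. We have $A\gtrsim\jap{k,\eta}^\sigma$, so $\norm{\jap v^Mg}_{H^\sigma}\lesssim\epsilon$. By \eqref{eq:trace}, the bound \eqref{eq:decay} holds with $\lambda_4$ in place of $\lambda'$. If $\iota=1$, then \eqref{eq:theta} gives $r\ge(1-2\nu)(|k|+|\eta|)$, and so $\norm g_{\lambda_4,s;1}\lesssim\epsilon$. All these bounds pass to the limit.

For $t\ge1$, equation \eqref{eq:g} gives
\[
\norm{\partial_tg}_{H^{\sigma-1}}\lesssim\jap t\sum_{\ell\ne0}\jap{\ell,\ell t}^{|\sigma-1|}|\rho_\ell|,
\]
and, if $\iota=1$,
\[
\norm{\partial_tg}_{\lambda'',s;1}\lesssim\jap t\sum_{\ell\ne0}\jap{\ell,\ell t}^\sigma e^{\lambda''((1+t)|\ell|)^s}|\rho_\ell|.
\]
Integrating from $t$ to $\infty$ yields \eqref{eq:scatter} and the last assertion of the theorem. For $t\le1$ they follow from the uniform bounds.

It remains to prove uniqueness. Let $f_1,f_2$ be two solutions in the stated class. Their forces are Lipschitz, because $\sigma>d/2$ and $\gamma\ge1$. Moreover,
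\[
\norm{\jap v^M(F_1-F_2)\cdot\nabla_vf_2}_{H^{-1}}\lesssim\norm{F_1-F_2}_{L^2}\norm{\jap v^Mf_2}_{L^\infty_xL^2_v}\lesssim\norm{\jap v^M(f_1-f_2)}_{H^{-1}}.
\]
A Lipschitz flow acts boundedly on this weighted $H^{-1}$ space, so Gr\"onwall's lemma gives $f_1=f_2$. \qed

\subsection{Proof of Theorem \ref{thm:2}}

Each $\cD_R$ is closed. Indeed, let data in $\cD_R$ converge in $\cX$, and hence in $L^1$. By \eqref{eq:flow} and the bound on $\mathcal V$, a subsequence of the flows converges locally uniformly. The coefficients
\[
\rho_k(t)=(2\pi)^{-d}\iint f_{in}\,e^{-i(k,kt)\cdot\Phi_{t,0}}\,dz\,dv
\]
then converge as well. The limit is a solution that obeys the same bound. By Proposition \ref{prop:interior}, the set $\bigcup_{R\in\mathbb N}\cD_R$ is therefore meagre.

Put $j=2P+4$ and $N=(j+1)(j+3)$. We show that \eqref{eq:poly} places the datum in this union. Since $F$ has mean zero, \eqref{eq:poly} gives $\norm{\mathcal V(t)}_{W^{1,\infty}}\lesssim\jap t^{2-N}$. So the flow has bounded displacement and is uniformly bi-Lipschitz. With $\mathcal Q_l=\T^d\times(l+[0,1]^d)$, it follows that
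\[
\sup_{t\ge0}\ \sum_{l\in\Z^d}\jap l^{2M}\norm{\nabla g(t)}^2_{L^\infty(\mathcal Q_l)}<\infty.
\]
Let $Y(t)=\norm{\jap v^Mg(t)}_{H^j}$. The Moser commutator inequality on each $\mathcal Q_l$ yields
\[
Y'\lesssim\jap t^{2-N}Y+\jap t^{j+1}\norm F_{H^j}.
\]
As $\gamma\ge1$, we have $\norm F_{H^{j+1}}\lesssim Y$. By interpolation,
\[
\norm F_{H^j}\lesssim\norm F_{L^2}^{\frac1{j+1}}\,Y^{\frac j{j+1}}\lesssim\jap t^{-j-3}(1+Y).
\]
Hence $Y'\lesssim\jap t^{-2}(1+Y)$, and $Y$ is bounded. Since $|\rho_k(t)|\lesssim\jap{k,kt}^{-j}Y(t)$, the datum lies in some $\cD_R$. \qed

\end{document}
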